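\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcounter{para}
\newcommand{\para}[1]{\par\medskip\noindent\refstepcounter{para}\textbf{\thepara. #1}\ }
\newtheorem*{mainthm}{Main theorem}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{cor}{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Tubed embeddings: optimal dimension\\ and critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Which Riemannian manifolds embed isometrically in a Euclidean space with a tubular neighborhood of fixed thickness, and in what dimension?
We show that polynomial growth and a local condition are necessary and sufficient, and that any large dimension exceeding the degree of growth will do.
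The local condition holds if the second derivatives of the metric are square-Dini continuous, but uniform continuity is not enough.
In particular, Nash's theorem fails for $C^2$ metrics.
\end{abstract}

\section*{Introduction}

\para{}\label{p:intro}
Unless stated otherwise, Riemannian manifolds are smooth, complete, and connected.
Following Anton Petrunin \cite{petrunin}, we call a smooth embedding $M\hookrightarrow\RR^d$ \emph{tubed} if its image is closed and, for some $\eps>0$, each point $\eps$-close to the image has a unique closest point on it.
We say that $M$ has \emph{growth of degree at most $k$} if, for some constant $A$,
\[\vol B(x,R)_M\le A\cdot R^k\quad\text{for all }x\in M\text{ and }R\ge1.\]
If this holds for some $k$, then $M$ has \emph{uniformly polynomial growth}.

Petrunin observed that an isometric tubed embedding in $\RR^d$ has bounded normal curvatures, and that the volume of its part in any Euclidean ball of radius $R\ge 1$ is $O(R^d)$.
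His main theorem says that uniformly polynomial growth suffices for such an embedding if $M$ has \emph{bounded geometry}; that is, $\inj M>0$ and the curvature tensor is bounded together with each of its covariant derivatives.
The dimension in his construction is at least exponential in $k$.

He also indicates how to treat uniformly $C^{2,\alpha}$-regular metrics, and singles out $C^{1,1}$ as the principal open case; compare the question of Vitali Kapovitch and Alexander Lytchak \cite[1.10]{KL}.
Recently Haoxuan Cheng \cite{cheng} showed that bounded curvature and positive injectivity radius cannot replace bounded geometry.

\para{}\label{p:main}
Let us say that $M$ is \emph{locally tubed in $\RR^m$} if there are $r>0$ and $\kappa$ such that every ball of radius $r$ in $M$ has a smooth isometric immersion in $\RR^m$ with normal curvatures at most $\kappa$.

\begin{mainthm}
A Riemannian manifold admits an isometric tubed embedding in a Euclidean space if and only if it is locally tubed in some $\RR^m$ and has uniformly polynomial growth.

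Moreover, there is a function $d_0(m)$ with the following property.
If $M$ is locally tubed in $\RR^m$ and has growth of degree at most $k$, then it admits an isometric tubed embedding in $\RR^d$ for every integer $d\ge d_0(m)$ such that $d>k$.
\end{mainthm}

The inequality $d>k$ cannot be relaxed.

\begin{prop}
For any integers $n,k\ge2$, there is an $n$-dimensional manifold with bounded geometry and growth of degree at most $k$ that has no isometric tubed embedding in $\RR^k$.
\end{prop}

\para{The local condition.}\label{p:local}
Let $\omega\colon[0,\infty)\to[0,\infty)$ be bounded and nondecreasing.
We call $M$ \emph{$C^{2,\omega}$-regular} if, for some $\Lambda$, each point is the center of a smooth chart onto the unit ball in which
\[\Lambda^{-1}\le (g_{pq})\le\Lambda,\qquad \|g\|_{C^2}\le\Lambda,\qquad |D^2g(x)-D^2g(y)|\le\Lambda\cdot\omega(|x-y|).\]
We say that $\Ric$ has \emph{modulus $\omega$} if it is bounded and changes by at most $\omega(t)$ under parallel translation along any geodesic of length $t\le1$.

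\begin{thm}
An $n$-dimensional Riemannian manifold $M$ is locally tubed in $\RR^{n(n+1)}$ in each of the following cases:
\begin{enumerate}
\item[(a)] $M$ is $C^{2,\omega}$-regular, and $\int_0^1\omega(t)^2\,\frac{dt}t<\infty$;
\item[(b)] $\inj M>0$, $\Ric$ has modulus $\omega$, and $\int_0^1\omega(t)\,\frac{dt}t<\infty$.
\end{enumerate}
\end{thm}

Each case includes all manifolds with bounded geometry.
So, for fixed $n$ and all large integers $k$, the least dimension that serves all $n$-manifolds with bounded geometry and growth of degree at most $k$ is exactly $k+1$.

\para{Counterexamples.}\label{p:counter}
The $C^{1,1}$ question has a negative answer.

\begin{thm}
Let $n\ge2$.
\begin{enumerate}
\item[(a)] There is a smooth metric on $\RR^n$ that is arbitrarily $C^2$-close to the Euclidean one, has uniformly continuous second derivatives, and admits no isometric immersion with bounded normal curvatures in any Euclidean space.
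\item[(b)] For a Baire generic $C^2$ metric on a closed $n$-manifold, no nonempty open subset admits a $C^{1,1}$ isometric immersion in any Euclidean space.
\end{enumerate}
\end{thm}

Recall that a $C^\beta$ metric on a closed manifold has a $C^\beta$ isometric embedding if $\beta>2$, by John Nash \cite{nash} and Howard Jacobowitz \cite{jacobowitz}; for $\beta<2$ see Anders K\"all\'en \cite{kallen}.
The case of $C^2$ metrics is recorded as open in \cite[Chapter 3]{delellis}, and (b) settles it.
Cheng's obstruction does not apply here.
It concerns writing the curvature density as a sum of Jacobians of Lipschitz functions, which is always possible for a $C^{1,1}$ metric since the connection form is Lipschitz.

\para{}\label{p:sharp}
Set $\omega_\alpha(t)=(\log(e+1/t))^{-\alpha}$.

\begin{thm}
For $n\ge4$, there is a smooth $C^{2,\omega_{1/2}}$-regular metric on $\RR^n$ that is bi-Lipschitz to the Euclidean one and admits no isometric immersion with bounded normal curvatures in any Euclidean space.
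\end{thm}

Together with \S\S\ref{p:main}--\ref{p:local}, this gives the critical exponent.

\begin{cor}
Let $n\ge4$ and $\alpha>0$.
All $C^{2,\omega_\alpha}$-regular $n$-manifolds with uniformly polynomial growth admit isometric tubed embeddings in Euclidean spaces if and only if $\alpha>\tfrac12$.
\end{cor}

\para{About the proofs.}
The plan for the main theorem comes from \cite{petrunin}: map a net of $M$ to a Euclidean space, interpolate, and correct the metric by Nash's theorem.
There, the net is mapped by the theorem of Robert Krauthgamer and James Lee \cite{KrL}.
Anton Bernshteyn and Jing Yu \cite{BY} later obtained coarse embeddings in a dimension linear in $k$.
We need only a Lipschitz map of bounded multiplicity, and we construct one for every $d>k$ (\S\S\ref{p:sparse}--\ref{p:sparse-proof}).
As in these papers, the Lov\'asz local lemma is applied scale by scale; we also use the exponential shifts of \cite{MPX} and the coloring trick of \cite{janson}.
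The correcting maps are built by Nash's localization \cite[Part D]{nash} and placed in the same space $\RR^d$ (\S\S\ref{p:sphere}--\ref{p:assemble}).

The theorem in \S\ref{p:local} follows the method of Matthias G\"unther \cite{guenther}, with paraproducts \cite{bony} in place of the Laplacian (\S\S\ref{p:norm}--\ref{p:local-proof}).

In the counterexamples, one wave added to the metric forces a quadratic function of $D^2f$ to increase for every isometric immersion $f$.
Further waves return the Hessian of the metric to its old value on a small set, while the increase survives; then we repeat.
Nested constructions of this kind go back to \cite{BK,mcmullen} and are used in \cite{cheng}; compare also the laminates in \cite{CFM}.
In the plane, the return takes many steps (\S\S\ref{p:plane}--\ref{p:counter-proof}).
In dimension four it takes seven, thanks to a quartic form of Raphael Robinson \cite{robinson} (\S\S\ref{p:quartic}--\ref{p:sharp-proof}).

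We write $df^2$ for the metric tensor induced by a map $f$ to a Euclidean space, and $X\lesssim Y$ for $X=O(Y)$.

\section*{Sparse maps}

\para{Theorem.}\label{p:sparse}
\textit{Let $V$ be a metric space in which every closed ball of radius $R\ge1$ has at most $A\cdot R^k$ points, and let $d>k$ be an integer.
Then there is a $1$-Lipschitz map $V\to\RR^d$ such that the inverse images of unit balls have uniformly bounded cardinality.}

\medskip

Choose $\kappa\in(k,d)$, then $\eta>0$, and then $\gamma>0$ so that
\begin{equation}\label{e:exponents}
k(1+2\gamma)<\kappa(1-\eta),\qquad \gamma d<\eta(d-\kappa).
\end{equation}
Call a map $V\to\RR^d$ \emph{$s$-sparse} if each half-open cube of the grid $s\cdot\ZZ^d$ has at most $s^\kappa$ points in its inverse image.

\para{Lemma.}\label{p:step}
\textit{Suppose $V$ is finite, $s$ is large in terms of $A$, $k$, $d$, and $Z\colon V\to\RR^d$ is $s$-sparse.
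Then there is a $(\sqrt d\cdot s^{-\gamma})$-Lipschitz map $\phi$ such that $Z+\phi$ is $s^{1-\eta}$-sparse.}

\begin{proof}
Set $t=s^{1-\eta}$, $T=s^\gamma$, and $R=s^{1+2\gamma}$.
Let $\zeta_y$, $y\in V$, be independent exponential random variables with mean $1$.
The function
\[\phi_1(x)=\max_{y\in V}\bigl\{s\cdot\min\{\zeta_y,T\}-s^{-\gamma}\cdot|x-y|\bigr\}\]
is $s^{-\gamma}$-Lipschitz and takes values in $[0,sT]$.
Only the points with $|x-y|\le R$ matter in the maximum.
Let the coordinates of $\phi$ be $d$ independent copies of $\phi_1$.

For any constants $c_y$, the density of $\max_y(\zeta_y-c_y)$ is at most $1$.
Indeed, the density of $\zeta_y-c_y$ at $r$ is at most the probability that $\zeta_y-c_y>r$.
So the density of the maximum at $r$ is at most the probability that exactly one of these variables exceeds $r$.
The truncation affects $\phi_1(x)$ with probability at most $AR^ke^{-T}\le t/s$.
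Hence $\phi(x)$ falls in a given cube of side $t$ with probability at most $(2t/s)^d$.

Given a cube $Q$ of the grid $t\cdot\ZZ^d$, let $N_Q$ be the number of points that $Z+\phi$ sends to $Q$.
These points lie in the set $S_Q=Z^{-1}(Q-[0,sT]^d)$, which has at most $(T+3)^ds^\kappa$ elements.
By \eqref{e:exponents},
\[\mathbb E N_Q\le (T+3)^d s^\kappa(2t/s)^d\le t^\kappa/4.\]
Color $V$ in $\Delta=\lceil A(2R)^k\rceil$ colors so that points of the same color are more than $2R$ apart.
The values of $\phi$ at the points of one color are independent.
Applying H\"older's inequality over the colors, we get
$\mathbb E e^{N_Q/\Delta}\le e^{(e-1)\mathbb EN_Q/\Delta}$.
Therefore the event $N_Q>t^\kappa$ has probability at most
\[p=\exp(-t^\kappa/(2\Delta)).\]
By \eqref{e:exponents}, $p$ decays faster than any power of $s$.

A point belongs to at most $(sT/t+2)^d$ of the sets $S_Q$.
Thus each of our events shares variables with at most $D=(T+3)^ds^\kappa\Delta(sT/t+2)^d$ others.
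For large $s$ we have $e\cdot p\cdot(D+1)\le1$.
By the Lov\'asz local lemma \cite[Chapter 5]{AS}, with positive probability none of the events occurs.
\end{proof}

\para{Proof of the theorem in \S\ref{p:sparse}.}\label{p:sparse-proof}
Define $s_j$ by $s_{j}=s_{j+1}^{1-\eta}$, where $s_0\ge2$ is so large that the lemma applies and $\sqrt d\sum s_j^{-\gamma}\le1$.
If $V$ is finite, then a constant map is $s_J$-sparse for some $J$.
Applying the lemma $J$ times, we get a $1$-Lipschitz $s_0$-sparse map.
It sends at most $2^ds_0^\kappa$ points to any open unit ball.

In general, exhaust $V$ by finite sets, translate the corresponding maps so that they vanish at a fixed point, and pass to a pointwise partial limit.
The bound for open unit balls survives.
\qed

\section*{Assembling the embedding}

\para{Lemma.}\label{p:sphere}
\textit{For every $l$ there is $D$ such that, for any $c>0$, a closed ball of dimension at most $l$ with any smooth metric has a smooth isometric embedding in the sphere of radius $c$ centered at the origin of $\RR^D$.}

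\begin{proof}
By Nash's theorem \cite[Theorem 2]{nash}, the ball embeds isometrically in a cube $[0,L]^{q}$, where $q$ depends only on $l$.
Map each factor $[0,L]$ to a simple unit-speed curve on the sphere of radius $c/\sqrt q$ in $\RR^3$.
\end{proof}

\para{The net.}\label{p:net}
The only-if part of the main theorem is Petrunin's observation; see \S\ref{p:intro}.
Suppose now that $M$ is locally tubed in $\RR^m$ and has growth of degree at most $k$.
After rescaling, each ball $B(v,100)$ has an isometric immersion $u_v$ in $\RR^m$ with normal curvatures at most $\tfrac1{100}$ and $u_v(v)=0$.

A geodesic of length $\ell<100$ in this ball goes to a curve with chord at least $\ell-\ell^2/200$.
In particular,
\begin{equation}\label{e:chord}
|u_v(x)-u_v(y)|\ge\tfrac45\cdot|x-y|_M\quad\text{for }x,y\in B(v,20),
\end{equation}
and there are no geodesic loops shorter than $100$.
By the Gauss formula and Klingenberg's lemma, $|\sec_M|\le\tfrac2{100^2}$ and $\inj M\ge 50$.

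Let $V\subset M$ be a maximal $1$-separated set.
By volume comparison, $V$ meets the assumption in \S\ref{p:sparse}, and every ball of radius $10$ contains at most $N=N(m)$ points of $V$.
Take $D$ from \S\ref{p:sphere} for $l=mN$, set $d_0=N(D+1)$, and fix $d\ge d_0$ such that $d>k$.

Choose a smooth function $\vartheta\colon\RR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
For $v\in V$, let $\theta_v=\vartheta(|u_v|)$ in $B(v,20)$ and $\theta_v=0$ elsewhere.
By \eqref{e:chord}, $\theta_v$ is supported in $B_v=B(v,3)$.
Also, $1\le\sum\theta_v^2\le N$.
Set
\[\rho_v=\theta_v\cdot\bigl(\textstyle\sum_w\theta_w^2\bigr)^{-1/2},\qquad\text{so that}\qquad \sum_v\rho_v^2=1.\]

\para{Claim.}\label{p:rough}
\textit{There are an integer $q$, a number $b>0$, and points $Z_v\in\tfrac1q\ZZ^d$ such that $|Z_v-Z_w|\le|v-w|_M+2$ and the map $F=\sum_v\rho_v^2\cdot Z_v$ satisfies
\[|x-y|_M\ge6\quad\Longrightarrow\quad|F(x)-F(y)|\ge b.\]}

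\begin{proof}
Let $Z^0\colon V\to\RR^d$ be the map from \S\ref{p:sparse}.
Choose the points $Z_v\in\tfrac1q\ZZ^d$ one by one, with $|Z_v-Z^0_v|\le1$.
We require that $Z_v$ avoid the affine hull of any $2N-1$ or fewer previously chosen points $Z_w$ with $|Z^0_w-Z^0_v|\le20$.
These hulls are proper subspaces, and their number is bounded independently of $v$ and $q$.
A proper affine subspace contains at most $p^{d-1}$ points of a cubical grid with $p^d$ points.
So the choice is possible for large $q$.

Set $V_x=\{v:\rho_v(x)\ne0\}$.
Then $Z(V_x)$ has diameter at most $8$, and its convex hull contains $F(x)$.
Suppose $|x-y|_M\ge6$ and $|F(x)-F(y)|\le1$.
Then $V_x\cap V_y=\emptyset$, and $Z^0(V_x\cup V_y)$ has diameter at most $19$.
Hence $F(x)$ and $F(y)$ lie in disjoint faces of a nondegenerate simplex of diameter at most $17$ with vertices in $\tfrac1q\ZZ^d$.
There are finitely many such simplices up to translation, and the claim follows.
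\end{proof}

\para{Local corrections.}\label{p:corrections}
For $v\in V$, let $W_v=\{w\in V:|v-w|_M<6\}$, listed starting with $v$.
The map $U_v=(u_w)_{w\in W_v}$ sends $B_v$ to the closed ball of radius $9\sqrt N$ in $\RR^{m|W_v|}$, and $dU_v^2=|W_v|\cdot g$.

On $B_v$ we have $\rho_w=0$ for $w\notin W_v$, and
\[\rho_w=\hat\rho_w\circ U_v\quad\text{for }w\in W_v,\qquad F-Z_v=\hat F_v\circ U_v.\]
Here $\hat\rho_w$ and $\hat F_v$ are smooth on the closed ball; they are given by the formulas above, with $t\mapsto t^{-1/2}$ modified for $t<1$.
They depend only on the list $(Z_w-Z_v)_{w\in W_v}$, and \emph{there are finitely many such lists}.
Therefore we can fix $\eps>0$ and $0<c\le\eps b/4$ so that all the tensors
\[G_v=\frac{|dy|^2}{|W_v|}-\eps^2\cdot d\hat F_v^2-c^2\cdot\sum_{w\in W_v}d\hat\rho_w^2\]
are positive definite.
The pullback of $G_v$ by $U_v$ is the restriction to $B_v$ of
\[g'=g-\eps^2\cdot dF^2-c^2\cdot\sum_wd\rho_w^2.\]

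For each of the finitely many metrics $G_v$, fix an embedding $S_v$ in the sphere of radius $c$ as in \S\ref{p:sphere}.
Extend $s_v=\rho_v\cdot(S_v\circ U_v)$ by zero to a smooth map $M\to\RR^D$.
Since $|S_v|=c$, we have $ds_v^2=\rho_v^2\cdot g'+c^2\cdot d\rho_v^2$.
Hence
\begin{equation}\label{e:sum}
\eps^2\cdot dF^2+\sum_vds_v^2=g.
\end{equation}
The maps $U_v$ have uniformly bounded differentials and Hessians, so the same is true for $F$ and $s_v$.

\para{Proof of the main theorem.}\label{p:assemble}
Choose linear isometric embeddings $L_v\colon\RR^D\to\RR^d$ one by one, so that the image of $L_v$ is orthogonal to $Z_w-Z_v$ and to the image of $L_w$ whenever $0<|v-w|_M<10$.
This is possible since $d\ge N(D+1)$.
Set
\[f=\eps\cdot F+\sum_vL_v\circ s_v.\]
At every point, the differentials of the summands have mutually orthogonal images.
By \eqref{e:sum}, $f$ is isometric.
Its Hessian is bounded, and $|f-\eps F|=c$.

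Let us show that
\begin{equation}\label{e:lower}
|f(x)-f(y)|\gtrsim\min\{1,|x-y|_M\}.
\end{equation}
If $|x-y|_M\ge6$, then $|f(x)-f(y)|\ge\eps b-2c\ge\eps b/2$.
Otherwise, choose $v\in V$ with $|v-x|_M<1$; then $\rho_v(x)\ge N^{-1/2}$.
Projecting to the image of $L_v$, we get $|f(x)-f(y)|\ge|s_v(x)-s_v(y)|$.
If $\rho_v(y)\le\rho_v(x)/2$, the right-hand side is at least $c\cdot\rho_v(x)/2$.
If not, then $y\in B_v$, and
\[|s_v(x)-s_v(y)|^2\ge\rho_v(x)\rho_v(y)\cdot|S_v(U_v(x))-S_v(U_v(y))|^2\gtrsim|x-y|_M^2\]
by \eqref{e:chord}, since the finitely many maps $S_v$ are bi-Lipschitz.

By \eqref{e:lower}, $f$ is an embedding with closed image.
Moreover, for some $K$, the component of $f(y)-f(x)$ normal to $f(M)$ at $f(x)$ is at most $K\cdot|f(y)-f(x)|^2$.
For $|x-y|_M\le1$ this follows from the Hessian bound and \eqref{e:lower}; otherwise, from \eqref{e:lower} alone.
Suppose that a point $z$ has two closest points $f(x)\ne f(y)$.
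Then $z-f(x)$ is normal, and
\[\tfrac12|f(y)-f(x)|^2=\langle z-f(x),f(y)-f(x)\rangle\le K\cdot|z-f(x)|\cdot|f(y)-f(x)|^2.\]
So $|z-f(x)|\ge\tfrac1{2K}$, and $f$ is tubed.
\qed

\para{Proof of the proposition in \S\ref{p:main}.}
We use expanders, as in the lower bound of \cite{KrL}.
There are $3$-regular graphs with arbitrarily large number $N$ of vertices and a uniform spectral gap \cite{HLW}.
For a map $f$ from the vertices to a Euclidean space, the gap bounds the mean of $|f(v)-f(w)|^2$ over all pairs by a constant times its mean over the edges.

Subdivide each edge into $L=\lfloor(N/\log N)^{1/(k-1)}\rfloor$ edges.
In the obtained graph, a ball of radius $1\le R\le L$ has $O(R)$ vertices.
A ball of radius $tL$ with $t\ge1$ has $O(L\cdot\min\{2^t,N\})$ vertices.
This is $O((tL)^k)$: if $2^t\le\sqrt N$, use $\sqrt N\lesssim L^{k-1}$, and otherwise use $N\lesssim L^{k-1}\log N\lesssim L^{k-1}t$.

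Attach these graphs to a ray, so that the gaps on both sides of each graph exceed its number of vertices.
The balls still have $O(R^k)$ vertices.
As in \cite{petrunin}, replace the vertices by unit $n$-spheres and the edges by standard connecting tubes.
We get a manifold $M$ with bounded geometry and growth of degree at most $k$.

Suppose $M$ has an isometric tubed embedding in $\RR^k$.
For each expander, half of its original vertices go to a ball of radius $O(L)$, and so do the subdivided edges at these vertices.
The volume bound in \S\ref{p:intro} gives $NL\lesssim L^k$, which is false for large $N$.
\qed

\section*{Local immersions}

\para{A norm.}\label{p:norm}
Fix $\omega$ as in \S\ref{p:local}, and for $j\ge0$ set
\[\eps_j=\sum_{i\ge0}(\tfrac34)^{|i-j|}\cdot(\omega(2^{-i})+2^{-i}).\]
Then $\sum\eps_j^2<\infty$; in case (b), also $\sum\eps_j<\infty$.
Note that $\tfrac34\le\eps_{j+1}/\eps_j\le\tfrac43$ and $\eps_j\ge2^{-j/2}$.
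For any Schwartz function $K$, we have
\begin{equation}\label{e:kernel}
\int|K(y)|\cdot\omega(2^{-j}|y|)\,dy\lesssim\eps_j.
\end{equation}

Let $v=\sum_{j\ge0}v_j$ be the Littlewood--Paley decomposition of a bounded function on $\RR^n$.
So $S_jv=v_0+\dots+v_j$ is given by the Fourier multiplier $\vartheta(2^{-j}|\eta|)$, and $S_{-1}=0$.
Call a real sequence $(a_j)$ \emph{slow} if $|a_j|\le1$ and $|a_{j+1}-a_j|\le\eps_j$.
Set
\[\|v\|=\sup_j\frac{4^j\|v_j\|_\infty}{\eps_j}+\sup_{a,l}\Bigl\|\sum_{j\le l}a_j\cdot D^2v_j\Bigr\|_\infty,\]
where $a$ runs over the slow sequences.
The functions with finite norm form a Banach space $\mathcal B$, and the norm is invariant under translations.
Taking $a_j=1$, we see that it controls the $C^{1,1}$-norm.
In turn, it is controlled by the $C^3$-norm.

\para{Lemma.}\label{p:para}
\textit{Suppose that the functions $b_j$ have spectra in the balls of radii $O(2^j)$, $\|b_j\|_\infty\le1$, and $\|b_{j+1}-b_j\|_\infty\le\eps_j$.
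Then $\|\sum_jb_jv_j\|\lesssim\|v\|$.}

\begin{proof}
Assume $\|v\|=1$; set $w^j=b_jv_j$ and $w=\sum w^j$.
We have $\|w^j\|_\infty\le4^{-j}\eps_j$, and there is an integer $c$ such that $(w^j)_i=0$ for $i\ge j+c$.
Hence $\|w_i\|_\infty\lesssim4^{-i}\eps_i$.

Let $a$ be slow.
By Bernstein's inequality, $\|D^2(w^j)_i\|_\infty\lesssim4^{i-j}\eps_j$.
Also, $|a_i-a_j|\lesssim(\tfrac43)^{|i-j|}\eps_j$.
Therefore
\[\sum_{i\le l}a_iD^2w_i=\sum_ja_jD^2S_lw^j+O\Bigl(\sum_j\eps_j^2\Bigr)=\sum_{j\le l-c}a_jD^2w^j+O(1).\]
Applying Bernstein's inequality to $b_0$ and $b_{i+1}-b_i$, we get $\|Db_j\|_\infty\lesssim2^j\eps_j$ and $\|D^2b_j\|_\infty\lesssim4^j\eps_j$.
So $D^2w^j=b_jD^2v_j+O(\eps_j^2)$.
It remains to note that the sequence $\tfrac12a_jb_j(x)$ is slow for every $x$.
\end{proof}

\para{Proposition.}\label{p:perturb}
\textit{If $h$ is a smooth compactly supported symmetric tensor on $\RR^n$ and $\|h\|$ is sufficiently small, then $|dx|^2+h$ is induced by a smooth map to $\RR^{n(n+1)}$ whose second derivatives are bounded independently of $h$.}

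\begin{proof}
Choose $n(n+1)/2$ vectors $\xi_a$ such that the tensors $\xi_a\otimes\xi_a$ form a basis of symmetric tensors and sum to the identity.
(Take a suitable linear image of the vectors $e_p+e_q$, $p\le q$.)
The map $e(x)=(\exp(i\,\xi_a\cdot x))_a$ to $\mathbb C^{n(n+1)/2}$ induces $|dx|^2$.
For a vector $X$ and a symmetric matrix $H$, the system
\[\partial_pe\cdot v=X_p,\qquad\partial_p\partial_qe\cdot v=H_{pq}\]
has a solution $v=E(X,H)$ with components $(r_a+i\,\xi_a\cdot X)\exp(i\,\xi_a\cdot x)$, where $\sum r_a\,\xi_a\otimes\xi_a=-H$.
By \S\ref{p:para}, $E$ is a bounded operator on $\mathcal B$.

Given a vector-valued $v\in\mathcal B$, set $\bar v_j=\tfrac12(S_{j-1}v+S_jv)$ and
\[X_p(v)=\sum_j\partial_p\bar v_j\cdot v_j,\qquad H_{pq}(v)=\sum_j\partial_p\partial_q\bar v_j\cdot v_j.\]
By \S\ref{p:para}, these quadratic maps come from bounded bilinear maps on $\mathcal B$.
Further,
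\[\partial_pv\cdot\partial_qv=\sum_j(\partial_p\bar v_j\cdot\partial_qv_j+\partial_q\bar v_j\cdot\partial_pv_j)=\partial_qX_p+\partial_pX_q-2H_{pq}.\]
Thus $e+v$ induces $|dx|^2+h$ provided that
\[v=-E\bigl(X(v),\,H(v)+\tfrac12h\bigr).\]
For small $\|h\|$, the right-hand side is a contraction of a fixed small ball in $\mathcal B$.
Let $v$ be its fixed point.

The translate $v(\,\cdot+\tau)$ is the unique small solution of the equation with translated $E$ and $h$.
These data depend smoothly on $\tau$, as an operator on $\mathcal B$ and an element of $\mathcal B$.
By the implicit function theorem, $\tau\mapsto v(\,\cdot+\tau)$ is a smooth map to $\mathcal B$.
Hence $v$ is smooth.
\end{proof}

\para{Proof of the theorem in \S\ref{p:local}.}\label{p:local-proof}
In case (a), use the given charts.
In case (b), use the theorem of Michael Anderson \cite{anderson}: if $\Ric$ is bounded and $\inj M>0$, then all balls of some fixed radius carry harmonic coordinates in which the metric is uniformly positive definite and uniformly bounded in $C^{1,1/2}$.
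In these coordinates,
\begin{equation}\label{e:ricci}
g^{pq}\partial_p\partial_qg=-2\Ric+Q(g,Dg)
\end{equation}
for a smooth function $Q$.
Interior $L^p$-estimates give a uniform $W^{2,2n}$-bound on $g$.

In both cases, make $g$ Euclidean at the origin by a linear change of coordinates.
Set $h(x)=\vartheta(|x|)\cdot(g(\lambda x)-g(0))$.
By \S\ref{p:perturb}, it suffices to show that $\|h\|\lesssim\lambda$ for small $\lambda>0$, uniformly in the chart.

\textit{(a)} By \eqref{e:kernel}, the remainders $R_j=D^2(h-S_jh)$ satisfy $\|R_j\|_\infty\lesssim\lambda\eps_j$.
Since $D^2h_j=R_{j-1}-R_j$, we get $\|h_j\|_\infty\lesssim\lambda4^{-j}\eps_j$.
For slow $a$, summation by parts gives
$\|\sum_{j\le l}a_jD^2h_j\|_\infty\lesssim\lambda(1+\sum\eps_j^2)$.

\textit{(b)} Extend $g(\lambda x)$ from the ball $|x|\le2$ to a uniformly Lipschitz and uniformly positive metric $\tilde g$ on $\RR^n$.
By \eqref{e:ricci}, the function $\phi=\tilde g^{pq}\partial_p\partial_qh$ has modulus of continuity $O(\lambda(\omega(t)+\sqrt t))$.
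Also, $\|D^2h\|_{L^{2n}}\lesssim\lambda$.
Fix $x$ and $j\ge1$.
Inverting the operator $\tilde g^{pq}(x)\partial_p\partial_q$ on the spectrum of $h_j$, we get
\[4^jh_j(x)=\int2^{jn}K(2^j(x-y))\cdot\bigl[\phi(y)+(\tilde g^{pq}(x)-\tilde g^{pq}(y))\partial_p\partial_qh(y)\bigr]dy,\]
where $K$ has zero integral and lies in a bounded family of Schwartz functions.
By \eqref{e:kernel}, the first term contributes $O(\lambda\eps_j)$.
By H\"older's inequality, the second contributes $O(\lambda2^{-j/2})$.
So $\|h_j\|_\infty\lesssim\lambda4^{-j}\eps_j$, which is evident for $j=0$ as well.
Since $\sum\eps_j<\infty$, we get $\|h\|\lesssim\lambda$.
\qed

\section*{Counterexample in the plane}

\para{}\label{p:plane}
In this section, subscripts of $f$, $u$, and $w$ denote partial derivatives.
If $f$ is $C^{1,1}$ and $g=df^2$, then
\begin{equation}\label{e:gauss}
f_{pr}\cdot f_{qs}-f_{ps}\cdot f_{qr}=\tfrac12(\partial_q\partial_rg_{ps}+\partial_p\partial_sg_{qr}-\partial_q\partial_sg_{pr}-\partial_p\partial_rg_{qs})
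\end{equation}
in the sense of distributions.
For smooth maps this is the product rule, and the general case follows by mollification.

\begin{prop}
Let $g_0$ be a smooth metric on a neighborhood $\Omega$ of a closed square $Q$ in the $(x,y)$-plane.
For any $C>0$, $d$, and $0<\delta<1$, there is $u\in C_c^\infty(\Omega)$ with all partial derivatives of order at most two less than $\delta$ in absolute value, such that no $C^{1,1}$ map $f\colon Q\to\RR^d$ satisfies
\begin{equation}\label{e:solution}
df^2=g_0+u\cdot dy^2,\qquad|f_{xx}|,\,|f_{xy}|,\,|f_{yy}|\le C.
\end{equation}
\end{prop}

Assume the contrary.
Call a function $u\in C_c^\infty(\Omega)$ with these bounds \emph{admissible}, and a map satisfying \eqref{e:solution} a \emph{solution} for $u$.
If $u^\nu\to u$ uniformly, then the solutions for $u^\nu$ have, up to translations, a partial $C^1$-limit, and it is a solution for $u$.
By \eqref{e:gauss},
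\[[f]:=f_{xx}\cdot f_{yy}-|f_{xy}|^2=K_0-\tfrac12u_{xx},\]
where the smooth function $K_0$ depends only on $g_0$.

We view $D^2u=(u_{xx},u_{xy},u_{yy})$ as a point of the cube $\mathcal C=(-\delta,\delta)^3$.
For a compact set $\Sigma\subset\mathcal C$ containing $0$, let $\beta(\Sigma)$ be the infimum of the numbers $\beta$ with the following property:
\begin{quote}
there is an open set $A\supset\Sigma$ such that every admissible $u$ has a solution with $|f_{xx}|^2\le\beta$ almost everywhere on $\{z\in Q:D^2u(z)\in A\}$.
\end{quote}
Clearly, $0\le\beta(\Sigma)\le C^2$.
Set $\Sigma_p=[-p,p]\times\{0\}\times\{0\}$ and $\eps=\delta/10$.
By the definition, $\beta(\Sigma_p)\to\beta(\Sigma_0)$ as $p\to0$.
Fix a smooth cutoff $\chi_0\colon\Omega\to[0,1]$ with compact support that equals $1$ on $Q$.

\para{Lemma.}\label{p:gain}
$\beta(\Sigma_0)\le\beta(\Sigma_\eps)-(\tfrac\eps{12C})^2$.

\begin{proof}
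Take $\beta>\beta(\Sigma_\eps)$ and a corresponding set $A$.
Choose a small ball $A'$ around $0$ such that $\bar A'+\Sigma_\eps\subset A$.
Let $\chi\colon\RR^3\to[0,1]$ be a smooth cutoff that equals $1$ on $A'$ and satisfies $\supp\chi+\Sigma_\eps\subset\mathcal C$.
For admissible $u$, set
\[u^\nu=u-\eps\nu^{-2}\cdot\chi_0\cdot\chi(D^2u)\cdot\cos\nu x.\]
Let $W$ be the set of interior points of $Q$ where $D^2u\in A'$.
For large $\nu$, the function $u^\nu$ is admissible, and $D^2u^\nu\in A$ on $W$.
So it has a solution $f^\nu$ with $|f^\nu_{xx}|^2\le\beta$ on $W$.
Pass to a partial limit $f$, and set $w=f^\nu-f$; so $w\to0$ in $C^1$.
On $W$, we have
\[-\tfrac\eps2\cos\nu x+o(1)=[f^\nu]-[f]=w_{xx}\cdot f^\nu_{yy}+f_{xx}\cdot w_{yy}-2f_{xy}\cdot w_{xy}-|w_{xy}|^2.\]

Let $\psi\in C_c^\infty(W)$ be a probability density.
Integrate the last identity against $\psi\cdot\cos\nu x$.
The two middle terms disappear in the limit.
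Indeed, $w_{yy}\cos\nu x$ and $w_{xy}\cos\nu x$ are bounded, and they are $y$-derivatives of uniformly small functions; so they tend to zero weakly.
By \eqref{e:gauss}, $\int\psi\cdot[w]\to0$, and therefore
$\int\psi|w_{xy}|^2\le2C\int\psi|w_{xx}|+o(1)$.
It follows that
\[\tfrac\eps4\le3C\int\psi|w_{xx}|+o(1).\]
Since $w_{xx}\to0$ weakly,
\[\beta\ge\int\psi|f^\nu_{xx}|^2=\int\psi|f_{xx}|^2+\int\psi|w_{xx}|^2+o(1)\ge\int\psi|f_{xx}|^2+(\tfrac\eps{12C})^2+o(1).\]
As $\psi$ is arbitrary, the lemma follows.
\end{proof}

\para{Lemma.}\label{p:slant}
\textit{Let $|r|\le1$, $e_r=(r^2,r,1)$, and $T(X)=X+a(X)\cdot e_r$ for a linear function $a\colon\RR^3\to\RR$.
If $X\pm a(X)\cdot e_r\in\mathcal C$ for all $X\in\Sigma$, then
\[\beta(\Sigma)\le\beta(T\Sigma)+(14C^2+1)\cdot|r|^3.\]}

\begin{proof}
Set $\partial=\partial_x-r\partial_y$ and $\Phi(f)=(f_x+rf_y,\ \sqrt2\,rf_y)$.
Then
\begin{align*}
|\partial\Phi(f)|^2&=|f_{xx}-r^2f_{yy}|^2+2r^2|f_{xy}-rf_{yy}|^2\\
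&=|f_{xx}|^2-2r^2[f]-4r^3f_{xy}\cdot f_{yy}+3r^4|f_{yy}|^2.
\end{align*}
So every solution satisfies
\begin{equation}\label{e:key}
\bigl|\,|\partial\Phi(f)|^2-|f_{xx}|^2+2r^2[f]\,\bigr|\le7C^2|r|^3.
\end{equation}

Take $\beta>\beta(T\Sigma)$ and a corresponding set $A$.
Choose a small open neighborhood $A'$ of $\Sigma$ such that $T(\bar A')\subset A$.
Let $\chi$ be a smooth cutoff equal to $1$ on $A'$ such that $X\pm a(X)\cdot e_r\in\mathcal C$ on its support; in particular, $|a|<1$ there.
Let $\phi$ be a smooth periodic function with $|\phi''|\le1$ and $\phi''=1$ on an interval.
For admissible $u$, set
\[\alpha=\chi_0\cdot(\chi a)(D^2u),\qquad u^\nu=u+\nu^{-2}\cdot\alpha\cdot\phi(\nu(rx+y)).\]
Then $D^2u^\nu=D^2u+\alpha\phi''\cdot e_r+o(1)$; so $u^\nu$ is admissible for large $\nu$.

Define $W$ as in \S\ref{p:gain}, and consider the open strips on which $\phi''=1$.
On their intersection with $W$, we have $D^2u^\nu\in A$ for large $\nu$.
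Choose solutions $f^\nu$ with $|f^\nu_{xx}|^2\le\beta$ there, and pass to a partial limit $f$.
Since $|[f^\nu]-[f]|\le\tfrac12r^2+o(1)$, inequality \eqref{e:key} gives
\[|\partial\Phi(f^\nu)|^2\le\beta-2r^2[f]+(7C^2+1)|r|^3+o(1)\]
on the same set.

The right-hand side is continuous, as $[f]=K_0-\tfrac12u_{xx}$.
So we get a bound on the increment of $\Phi(f^\nu)$ along every segment in this set that is parallel to $\partial$.
The strips are parallel to $\partial$ and become dense, and $\Phi(f^\nu)\to\Phi(f)$ uniformly.
Hence the bound passes to $\Phi(f)$ along every segment in $W$ parallel to $\partial$.
That is,
\[|\partial\Phi(f)|^2\le\beta-2r^2[f]+(7C^2+1)|r|^3\]
almost everywhere in $W$.
It remains to apply \eqref{e:key} to $f$.
\end{proof}

\para{Proof of the proposition in \S\ref{p:plane}.}
Let $0<r<\tfrac12$ and $p\le\eps$.
Apply \S\ref{p:slant} three times, starting with $\Sigma_p$.
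Use the vectors $e_r$, $e_{-r}$, $e_0$ and the functions $a(X)=-X_1$, $X_3$, $-X_3$, respectively.
The points of $\Sigma_p$ move as follows:
\[(t,0,0)\mapsto((1-r^2)t,-rt,-t)\mapsto((1-2r^2)t,0,-2t)\mapsto((1-2r^2)t,0,0).\]
All the points required in \S\ref{p:slant} have coordinates at most $4\eps<\delta$ in absolute value.
Hence
\[\beta(\Sigma_p)\le\beta(\Sigma_{(1-2r^2)p})+2(14C^2+1)\cdot r^3.\]
Iterate this inequality $\lfloor r^{-5/2}\rfloor$ times, starting with $p=\eps$, and let $r\to0$.
The segment shrinks to $\Sigma_0$, while the total error is $O(\sqrt r)$.
So $\beta(\Sigma_\eps)\le\beta(\Sigma_0)$, which contradicts \S\ref{p:gain}.
\qed

\para{Proof of the theorem in \S\ref{p:counter}.}\label{p:counter-proof}
\textit{(a)} Choose a locally finite family of disjoint discs $\Omega_j\subset\RR^2$, each containing a square.
Let $u^j$ be provided by \S\ref{p:plane} for the Euclidean metric on $\Omega_j$, $C=d=j$, and $\delta=\delta_0/j$ with small $\delta_0$.
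The second derivatives of the metric $dx^2+(1+\sum u^j)\,dy^2$ tend to zero at infinity; so they are uniformly continuous.
Its product with $\RR^{n-2}$ has bounded Christoffel symbols.
Hence an isometric immersion with bounded normal curvatures would have bounded second partial derivatives.
This is impossible on $\Omega_j$ for large $j$.

\textit{(b)} Choose countably many closed two-dimensional coordinate squares so that every nonempty open set contains one of them.
For such a square $Q$ and positive integers $C$ and $d$, consider the $C^2$ metrics whose restriction to $Q$ is induced by a map to $\RR^d$ with second derivatives bounded by $C$.
By the Arzel\`a--Ascoli theorem, they form a closed set.
This set has empty interior: smooth metrics are dense, and the perturbation in \S\ref{p:plane} extends to the manifold with $C^2$-norm $O(\delta)$.
It remains to apply Baire's theorem.
\qed

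\section*{Critical exponent}

\para{A quartic form.}\label{p:quartic}
Consider the following variant of Robinson's form \cite{robinson} on $\RR^4$:
\[P(\eta)=K\cdot\sum_{p=1}^3\eta_p^2(\eta_p-\eta_4)^2+\eta_1\eta_2\eta_3(\eta_1+\eta_2+\eta_3-2\eta_4).\]
Let $\xi_0=(1,1,1,1)$, and let $\xi_1,\dots,\xi_7$ be the other vectors in $\{0,1\}^3\times\{1\}$.
On the unit sphere, the sum over $p$ is comparable to the squared distance to the eight lines $\RR\xi_i$.
The last term is positive at $\xi_0$ and vanishes with its gradient at $\xi_1,\dots,\xi_7$.
So we can fix a large $K$ such that
\[P(\eta)\gtrsim\dist(\eta,\RR\xi_1\cup\dots\cup\RR\xi_7)^2\quad\text{for }|\eta|=1.\]
Alternating signs $\sigma_i=\pm1$ on the vertices of the cube, with $\sigma_0=1$, satisfy
\begin{equation}\label{e:cube}
\sum_{i=0}^7\sigma_i\cdot\xi_i\otimes\xi_i=0.
\end{equation}

Any three of the vectors $\xi_i$ are linearly independent.
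Therefore, if two unit vectors are coplanar with $\xi_0$ and close to the zero set of $P$, then they are close to the same line $\RR\xi_i$.
It follows that
\begin{equation}\label{e:wedge}
|\eta\wedge\zeta|^2\lesssim\sqrt{P(\eta)}\cdot|\zeta|^2+|\eta|^2\cdot\sqrt{P(\zeta)}\qquad\text{if}\quad\eta\wedge\zeta\wedge\xi_0=0.
\end{equation}

Let $P^{pqrs}$ be the symmetric tensor of $P$.
For a symmetric matrix $H$ with entries in $\RR^d$, set
\[P[H]=P^{pqrs}H_{pq}\cdot H_{rs},\qquad\Gamma[H]_{pqrs}=H_{pr}\cdot H_{qs}-H_{ps}\cdot H_{qr}.\]
Fix $i\ge1$ and take linear coordinates $(t,y)$ with $t=\xi_i\cdot z$.
Since $P$ and its gradient vanish at $dt$, we have $P[H]=P_i[H]+\Lambda_i\Gamma[H]$, where $\Lambda_i$ is a linear function and
\[P_i[H]=6P^{ttpq}H_{tp}\cdot H_{tq}+4P^{tpqr}H_{tp}\cdot H_{qr}+P^{pqrs}H_{pq}\cdot H_{rs};\]
here $p,q,r,s$ run over the $y$-coordinates.
Note that $P_i$ does not involve $H_{tt}$.

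Write $P(s\,dt+\eta)=A(\eta)s^2+B(\eta)s+P(\eta)$ for $\eta$ dual to $y$.
For a smooth compactly supported map $h$, take the Fourier transform in $y$ and set $\hat k=-\sqrt{-1}\cdot\widehat{\partial_th}$.
On each hyperplane $t=\mathrm{const}$, we get
\[\int P_i[D^2h]\,dy=\int\bigl(A|\hat k|^2+B\operatorname{Re}\langle\hat k,\hat h\rangle+P|\hat h|^2\bigr)\,d\eta.\]
Since $P\ge0$, the integrand is a nonnegative Hermitian form in $(\hat k,\hat h)$.
Consequently,
\begin{equation}\label{e:jensen}
\text{mollification of $h$ in $y$ does not increase }\textstyle\int P_i[D^2h]\,dy.
\end{equation}

\para{The metrics.}\label{p:metrics}
Extend $\xi_j$, $\sigma_j$, $P_j$, $\Lambda_j$ periodically with period $8$.
Fix a large multiple $j_0$ of $8$.
Set $L_{j_0}=1$, and for $j\ge j_0$ define
\begin{gather*}
\eps_j=(j\log j)^{-1/2},\qquad\tau_j=j^{-2},\\
\ell_j=\tau_jL_j,\qquad\nu_j=(\tau_j^2L_j)^{-1},\qquad L_{j+1}=\tau_j^3L_j,\qquad t_j(z)=\nu_j\,\xi_j\cdot z.
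\end{gather*}
Choose smooth $2\pi$-periodic functions $\phi$ and $w$ such that $\phi''=1$ on $[-2,2]$, and $w\ge0$ has mean $1$ and is supported in $I=[-1,1]+2\pi\ZZ$.

Let $G_{j_0}=\{0\}\subset\RR^4$.
Let $G_{j+1}$ be the closed $L_j$-neighborhood of $G_j$, intersected with $\{t_j\in I\}$ if $8\nmid j$.
These sets are nonempty.
Choose cutoffs $\chi_j$ that equal $1$ in the $2L_j$-neighborhood of $G_j$, are supported in its $3L_j$-neighborhood, and satisfy $|D^p\chi_j|\lesssim L_j^{-p}$ for $p\le3$.
On $\supp\chi_{j+1}$ we have $\chi_j=1$ and, if $8\nmid j$, also $\phi''(t_j)=1$.

We split the indices into \emph{blocks} $\{b,\dots,b+7\}$ with $8\mid b$.
For each block, set $a_b=\eps_b\cos t_b$ and
\[v_b=-\nu_b^{-2}\chi_ba_b,\qquad v_j=\nu_j^{-2}\sigma_j\chi_ja_b\cdot\phi(t_j)\quad\text{for }b<j\le b+7.\]
Then $|D^3v_j|\lesssim\eps_j\nu_j$, and
\begin{equation}\label{e:waves}
D^2v_j=\sigma_j\chi_ja_b\cdot\phi''(t_j)\cdot\xi_j\otimes\xi_j+O(\tau_j),
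\end{equation}
with the factor $\phi''(t_j)$ omitted for $j=b$.
Set
\[u_J=\sum_{j_0\le j<J}v_j,\qquad g_J=|dz|^2+u_J\cdot dz_1^2.\]
The functions $u_J$ are uniformly small in $C^1$ and supported in the ball of radius $3$.

\textit{The metrics $g_J$ are $C^{2,\omega_{1/2}}$-regular, uniformly in $J$.}
Indeed, by \eqref{e:cube} and \eqref{e:waves}, a whole block contributes $O(\tau_b)$ to $D^2u_J$ on $\supp\chi_{b+8}$.
The supports are nested.
So, at any point, all but at most two blocks in the sum $\sum_{i\le j<J}D^2v_j$ either vanish or cancel in this way, and the sum is $O(\eps_i)$.
In particular, $D^2u_J$ is uniformly bounded.
If $\nu_i^{-1}\le|z-z'|<\nu_{i-1}^{-1}$, then
\[|D^2u_J(z)-D^2u_J(z')|\lesssim|z-z'|\sum_{j<i}\eps_j\nu_j+\eps_i\lesssim\eps_i\lesssim\omega_{1/2}(|z-z'|),\]
since $\log\nu_i\lesssim i\log i$.

\para{Smoothing.}\label{p:smoothing}
Suppose that $8\mid J$ and $g_J$ is induced on the ball of radius $10$ by a smooth map $f_J$ to $\RR^d$ with $|D^2f_J|\le C$.
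Our aim is to bound $J$ in terms of $C$ and $d$.
From now on, constants may depend on $C$ and $d$, but not on $j$ or $J$.

Define $f_j=f_{j+1}*\mu_j$ for $j_0\le j<J$, where $\mu_j$ is a standard even mollifier of radius $\ell_j$.
It acts in all four variables if $8\mid j$, and only along the hyperplanes $t_j=\mathrm{const}$ otherwise.
Then $|D^2f_j|\le C$.
The three differences
\[df_j^2-(df_{j+1}^2)*\mu_j,\qquad g_{j+1}-g_j,\qquad g_j*\mu_j-g_j\]
are $O(\ell_j^2)$.
Summing up, we get $df_j^2=g_j+O(\ell_j^2)$.
So, by \eqref{e:gauss}, there is a fixed linear map $\mathcal R$ such that
\begin{equation}\label{e:weak}
\int\theta\cdot\Gamma[D^2f_j]=\int\theta\cdot\mathcal R(D^2u_j)+O(\ell_j^2\cdot\|D^2\theta\|_{L^1})
\end{equation}
for any test function $\theta$.
Here $\mathcal R(D^2u)_{1212}=-\tfrac12\partial_2^2u$.

Fix a smooth even function $\psi$ supported in the unit ball with $\int\psi^2=1$.
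Set
\[\theta_j(y)=L_j^{-4}\psi^2(y/L_j),\qquad\Psi_j=\theta_j*P[D^2f_j].\]
In the rest of this paragraph and in the next two, we fix $j$ and $z\in G_j$, and write $\tau=\tau_j$ and $\theta=\theta_j(\,\cdot-z)$.
Since $\nu_jL_{j+1}=\tau$, we have
\begin{equation}\label{e:average}
\int\theta\cdot w(t_j)\cdot P[D^2f_{j+1}]=\int\theta\cdot w(t_j)\cdot\Psi_{j+1}+O(\tau),
\end{equation}
and the same holds without the factor $w(t_j)$.

Let us remove the cutoff $\theta$.
Pass to the maps $y\mapsto L_j^{-2}f(z+L_jy)$ for $f=f_j,f_{j+1}$.
This preserves second derivatives and makes $\theta=\psi^2$, $\ell_j=\tau$, and $\nu_j=\tau^{-2}$.
Let $h$ be the product of $\psi$ and the difference between $f_{j+1}$ and its first-order Taylor polynomial at $0$.
Then
\[D^2h=\psi D^2f_{j+1}+E,\qquad D^2(h*\mu_j)=\psi D^2f_j+E+O(\tau),\]
where $E$ is supported in the unit ball and is $O(1)$-Lipschitz.
Therefore, for a fixed quadratic form $q$,
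\begin{equation}\label{e:cutoff}
\int\theta\cdot\bigl(q[D^2f_{j+1}]-q[D^2f_j]\bigr)=\int\bigl(q[D^2h]-q[D^2(h*\mu_j)]\bigr)+O(\tau).
\end{equation}
Indeed, the mixed term pairs $D^2f_{j+1}-D^2f_j$ with $\psi E$; it is $O(\tau)$, as we see by moving the mollifier to $\psi E$.
If $8\nmid j$, then \eqref{e:cutoff} holds also for the integrals over each hyperplane $t_j=\mathrm{const}$.

\para{Lemma.}\label{p:return}
\textit{If $b<j\le b+7$, then
\[\Psi_j(z)+\lambda_j\cdot a_b(z)\le\int\theta\cdot w(t_j)\cdot\Psi_{j+1}+O(\tau),\]
where $\lambda_j=\sigma_j\Lambda_j\mathcal R(\xi_j\otimes\xi_j)$.}

\begin{proof}
The form $P_j$ involves only derivatives of $Df_j$ along the hyperplanes, and these can be put on $\mu_j$.
So $P_j[D^2f_j]$ is $O(1/\ell_j)$-Lipschitz, whereas $w(t_j)$ has mean $1$ and period of order $\tau\ell_j$.
This observation, followed by \eqref{e:jensen} and \eqref{e:cutoff} on each hyperplane, gives
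\[\int\theta P_j[D^2f_j]=\int\theta w(t_j)P_j[D^2f_j]+O(\tau)\le\int\theta w(t_j)P_j[D^2f_{j+1}]+O(\tau).\]
Substitute $P_j=P-\Lambda_j\Gamma$, and apply \eqref{e:weak} to $f_j$ and $f_{j+1}$.
The errors are $O(\ell_j^2/L_j^2+\ell_{j+1}^2\nu_j^2)=O(\tau)$.
We obtain
\[\Psi_j(z)+\int\theta\cdot\Lambda_j\mathcal R\bigl(w(t_j)D^2u_{j+1}-D^2u_j\bigr)\le\int\theta w(t_j)P[D^2f_{j+1}]+O(\tau).\]
Both $D^2u_j$ and $a_b$ are $O(\tau/L_j)$-Lipschitz.
By \eqref{e:waves}, the integral on the left equals $\lambda_ja_b(z)+O(\tau)$.
It remains to apply \eqref{e:average}.
\end{proof}

\para{Lemma.}\label{p:gain4}
\textit{There is $c>0$ such that, if $8\mid j$, then
\[\Psi_j(z)+c\cdot\eps_j^2\le\int\theta\cdot\Psi_{j+1}+O(\tau).\]}

\begin{proof}
Rescale as in \S\ref{p:smoothing}.
Let $m(\eta)=\sqrt{P(\eta)}$ for $|\eta|>1/\tau$ and $m(\eta)=0$ otherwise.
Set $\mathcal D=\|m\hat h\|_{L^2}$.
By Plancherel's theorem,
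\[\int\bigl(P[D^2h]-P[D^2(h*\mu_j)]\bigr)=\int P\cdot(1-|\hat\mu_j|^2)\cdot|\hat h|^2\gtrsim\mathcal D^2,\]
where $\hat\mu_j$ is the multiplier of the mollifier.
By \eqref{e:average} and \eqref{e:cutoff}, it suffices to show that $\eps_j\lesssim\mathcal D+\tau$.

Set $\gamma=\Gamma_{1212}$, and use the same letter for its polarization.
By \eqref{e:waves} and \eqref{e:weak},
\[\int\theta\cos t_j\cdot\gamma[D^2f_{j+1}]=-\tfrac14\eps_j+O(\tau).\]
On the other hand,
\[\theta\cdot\gamma[D^2f_{j+1}]=\gamma[D^2h]-2\gamma[D^2h,E]+\gamma[E].\]
Let us integrate these three terms against $\cos t_j$.

The last term gives $O(\tau)$, since $E$ is Lipschitz.
In the middle term, up to an error $O(\tau)$, we may discard the frequencies of $E$ above $1/\tau$.
Then only the frequencies of $h$ within $1/\tau$ of $\pm\tau^{-2}\xi_0$ matter.
There $m(\eta)\gtrsim|\eta|^2$, so this term gives $O(\mathcal D+\tau)$.

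The first term gives at most a constant times
\[\int|\eta\wedge\zeta|^2\cdot|\hat h(\eta)|\cdot|\hat h(\zeta)|\,d\eta,\qquad\text{where }\zeta=\eta-\tau^{-2}\xi_0.\]
For these pairs, \eqref{e:wedge} holds with $m$ in place of $\sqrt P$.
Indeed, if $|\eta|\le1/\tau$, then $m(\zeta)\gtrsim|\zeta|^2$, and the same holds with $\eta$ and $\zeta$ switched.
By the Cauchy--Schwarz inequality, the integral is $O(\mathcal D\cdot\|D^2h\|_{L^2})=O(\mathcal D)$.
\end{proof}

\para{Proof of the theorem in \S\ref{p:sharp}.}\label{p:sharp-proof}
In the setting of \S\ref{p:smoothing}, let $\beta_j=\sup_{G_j}\Psi_j$; note that $|\beta_j|\lesssim1$.
The weights in the last two lemmas are supported in $G_{j+1}$ and have integral $1+O(\tau_j)$.
Apply \S\ref{p:return} for $j=b+7,\dots,b+1$.
On the support of each weight, $a_b$ varies by $O(\tau_b)$.
So we get
\[\Psi_{b+1}+(\lambda_1+\dots+\lambda_7)\cdot a_b\le\beta_{b+8}+O(\tau_b)\quad\text{on }G_{b+1}.\]
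The average of $a_b=\eps_b\cos t_b$ against any translate of $\theta_b$ is $O(\tau_b)$.
Hence \S\ref{p:gain4} implies that
\[\beta_b+c\cdot\eps_b^2\le\beta_{b+8}+O(\tau_b).\]
Since $\sum\eps_b^2=\infty$ and $\sum\tau_b<\infty$, the number $J$ is bounded in terms of $C$ and $d$.

Finally, place all the perturbations $u_J$ with $8\mid J$ in disjoint balls of radius $10$ in $\RR^4$, and take the product of the obtained metric with $\RR^{n-4}$.
By \S\ref{p:metrics}, this metric is $C^{2,\omega_{1/2}}$-regular and bi-Lipschitz to the Euclidean one.
An isometric immersion with bounded normal curvatures would provide maps $f_J$ with the same $C$ and $d$ for all $J$, a contradiction.
\qed

\section*{Final remarks}

\para{}
We have not optimized $d_0$.
Our value is exponential in the dimension, because of the multiplicity $N$ of the covering.
So the main theorem gives the optimal dimension only when the degree of growth is large compared with $m$.

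In dimensions $2$ and $3$, the theorem in \S\ref{p:local} applies for $\alpha>\tfrac12$, and \S\ref{p:counter} gives a counterexample for some modulus of continuity.
We do not know the critical exponent there.
The argument for \S\ref{p:sharp} does not carry over: by Hilbert's theorem, a nonnegative quartic form in at most three variables is a sum of squares, so it cannot vanish at all but one of the vectors in a relation like \eqref{e:cube}.

\para{Question.}
\textit{Suppose that all balls of some fixed radius in an $n$-manifold admit isometric immersions in a Hilbert space with uniformly bounded normal curvatures.
Is the manifold locally tubed in $\RR^m$ for some $m=m(n)$?}

\medskip

An affirmative answer would make $d_0$ depend only on $n$ in the full generality of the main theorem.

\end{document}
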